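# The fluctuation exponent of a Poisson-forced Hamilton–Jacobi equation is of order 1/d

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Pareto fronts of random points in $\mathbb R^{d+1}$ evolve by a Hopf–Lax recursion with Poisson noise. We study this recursion with a quadratic cost, for which it is a randomly kicked Hamilton–Jacobi equation on $\mathbb R^d$, or a directed polymer at zero temperature. We prove that in every dimension its fluctuations at time $n$ lie between $n^{c/d}$ and $n^{C/d}$, where $c$ and $C$ are absolute constants. Thus the growth exponent has the order $1/d$ predicted for the Kardar–Parisi–Zhang class, and the model has no finite upper critical dimension. As an application, we obtain two-sided bounds on the rate of convergence to the continuum limit.

## 1 Introduction

Consider a Poisson process of unit intensity in the positive orthant of $\mathbb R^{d+1}$. Non-dominated sorting removes its minimal points, then the minimal points of what remains, and so on. Calder, Esedoḡlu and Hero [10] proved that the resulting fronts approach the level sets of a solution of a Hamilton–Jacobi equation. We ask how large the error in such a continuum limit is, and how it depends on $d$.

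The fronts obey a simple recursion. Write the $k$th front as the graph of a function $\varphi_k$ over the hyperplane orthogonal to the diagonal, and the orthant as the epigraph of a function $\Phi$. Given the first $k$ fronts, the points above them are still Poisson. Recording each point by its position $x$ and its height $w$ above the front gives

$$\varphi_{k+1}(z)=\min_{(x,w)\in\Pi_{k+1}}\{\varphi_k(x)+w+\Phi(z-x)\},\tag{1.1}$$

where the *layers* $\Pi_k$ are independent Poisson processes of unit intensity on $\mathbb R^d\times[0,\infty)$. Recursions of this form are expected to belong to the Kardar–Parisi–Zhang (KPZ) class [14], with fluctuations of order $n^{\chi(d)}$ after $n$ steps and an exponent that does not depend on the details of $\Phi$.

For planar sorting, Baik, Deift and Johansson [2] proved that $\chi(1)=1/3$. The behavior of $\chi(d)$ for large $d$ has been disputed since the 1980s. Wolf and Kertész [24] conjectured the value $1/(2d+1)$, Kim and Kosterlitz [16] the value $1/(d+2)$, and Oliveira [21] the value $7/(8d+13)$. Other arguments predict that $\chi(d)$ vanishes above a finite upper critical dimension [18].

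Published bounds do not decide between these predictions; see the survey [17]. Bollobás and Brightwell [8] proved $\chi\le1/2$ for longest chains, and Cook and Calder [11] obtained convergence rates for non-uniform densities. In first-passage percolation, Benjamini, Kalai and Schramm [7] bounded the variance by $Cn/\log n$. For recent progress on rotationally invariant models, see Basu, Sidoravicius and Sly [6] and Armstrong and Bou-Rabee [1]. The classical lower bounds of Newman and Piza [20] concern the plane.

We determine the order of $\chi(d)$ for the quadratic cost $\Phi(z)=|z|^2/2$. This is a variant of the Poisson-forced equations of Bakhtin, Cator and Khanin [4] and Bakhtin [3]; see [5] for their place in the KPZ problem. Section 1.1 states the result. Section 2 develops the convex structure behind it, and Section 3 completes the proof.

### 1.1 Main result

For $y,z\in\mathbb R^d$ set

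$$T_n(y,z)=\min_{(x_i,w_i)\in\Pi_i}\Big\{|x_1-y|^2+\sum_{i=1}^n w_i+\frac12\sum_{i=1}^{n-1}|x_{i+1}-x_i|^2+|z-x_n|^2\Big\}.$$

We call a sequence $(x_i,w_i)$ a *path*, the $w_i$ its *marks*, and the expression in braces its *cost*. Up to half a step at each end, this is (1.1) with quadratic $\Phi$. It is also the fundamental solution of $u_t+\frac12|Du|^2=0$, with kicks at half-integer times that add $w$ at the Poisson points and $+\infty$ elsewhere.

Write $T_n=T_n(0,0)$. Concatenation shows that $\mathbb ET_n$ is subadditive, so $\mu=\lim \mathbb ET_n/n$ exists and $\mathbb ET_n\ge\mu n$.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for every $d\ge1$ and all $n\ge n_0(d)$,*

$$n^{c/d}\le(\operatorname{Var}T_n)^{1/2}\le\big(\mathbb E|T_n-\mu n|^2\big)^{1/2}\le n^{C/d}.$$

The upper bound is the main part of the theorem. Theorem 5 gives consequences for the continuum limit and for minimizing paths.

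We do not prove that $\log\operatorname{Var}T_n/\log n$ converges. The proof also uses the quadratic form of $\Phi$ in an essential way, so it does not cover the orthant itself.

Throughout, $c,C$ denote positive absolute constants, and $c_d,C_d$ may depend on $d$. Their values may change from line to line.

### 1.2 Motivation

A path is optimal when no detour improves it. In coordinates that follow the path, each detour imposes a linear constraint on the positions and marks. The optimal path therefore behaves like a uniform point of a convex body, and the constraints carry Lagrange multipliers. Let $N(s)$ be the total multiplier of the detours that cover a given time interval of length $s$. The cheapest of them costs about $1/N(s)$, and this is the size of the fluctuations at scale $s$. So we should show that $N$ loses a fraction of order $1/d$ when $s$ doubles.

This loss comes from detours that start near the interval. Suppose one of them typically costs much less than $d/N$. Then the past and the future each confine the optimal path to a short list of locations. The two lists are conditionally independent, and are spread over a region larger by a factor exponential in $d$, so they do not meet. This contradiction bounds the loss by $CN/d$.

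Conversely, if the loss were much smaller, cost could be exchanged almost freely between distant parts of the path. The central limit theorem would amplify these exchanges beyond $d/N$. This is impossible, because an optimal path is determined by its endpoints, which carry only $O(d)$ entropy per scale. A similar confinement effect underlies the front corrections of Brunet and Derrida [9].

## 2 Analysis of the variational problem

We use the following standard facts.

- *Prékopa's theorem* [22]: marginals of log-concave functions are log-concave.
- *The Mecke formula* [19]: summing over all choices $\gamma=(x,w)$ of one point from each layer, $\mathbb E\sum_\gamma f(\gamma,\Pi\setminus\gamma)=\int\mathbb Ef(\gamma,\Pi)\,dx\,dw$ for $f\ge0$.
- *The Harris inequality* [19]: decreasing functions of a Poisson process are positively correlated.
- *The maximal inequality*: a stationary random measure $m$ on $\mathbb R$ of intensity $a$ satisfies $\mathbb P(m([0,f])>\lambda f\text{ for some }f>0)\le a/\lambda$.

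Translating each layer by its own vector preserves the law of the environment. We call such a map a *shear*. A linear shear gives

$$T_n(y,z)\overset{\text{law}}{=}T_n+\frac{|y-z|^2}{2n}.\tag{2.1}$$

For earlier uses of this symmetry, see [13, 4, 12].

### 2.1 Basic properties

To make all times equivalent, we work mostly with loops. Fix integers $n\ge3$ and $1\le t\le n$, and index the layers by $\mathbb Z_n$. Put $\kappa_t=2\cosh(1/t)-2\in[t^{-2},2t^{-2}]$. A *loop* $\gamma=(x,w)$ chooses one point from each layer. Its energy is

$$H(\gamma)=\sum_iw_i+Q(x),\qquad Q(x)=\frac12\sum_i|x_{i+1}-x_i|^2+\frac{\kappa_t}2\sum_i|x_i|^2=\frac12\langle x,Ax\rangle,$$

where $A$ is an $n\times n$ matrix. Almost surely the energies are distinct, and finitely many lie below any level. Let $\Gamma=(X,W)$ be the minimizer and $L=L_{n,t}$ its energy.

Choosing in each layer the point that minimizes $w+|x|^2$ shows that $L$ has all moments and $\mathbb EL\le C_dn$. We have

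$$\mathbb E|X_0|^2\le C_dt^2,\qquad c_d\le\mathbb EW_0\le C_d.\tag{2.2}$$

Only the lower bound needs comment. Since $\det A=2\cosh(n/t)-2\ge1$, the mean of $\sum_\gamma\exp(-Q(x)-\beta\sum w_i)$ is at most $\beta^{-n}(2\pi)^{nd/2}$. Jensen's inequality gives $\beta\,\mathbb EW_0\ge\log\beta-C_d$, and we take $\beta$ large.

**Lemma 1.** *Let $\Pi$ be a Poisson process of unit intensity on $E\times[0,\infty)$, where $E$ is a finite union of copies of $\mathbb R^d$. Let $\mathcal S$ be a measurable family of finite subsets of $E$. For measurable $f:\mathcal S\to\mathbb R$, let $P(f)$ be the probability that every subset of $\Pi$ whose set of positions $S$ lies in $\mathcal S$ has total mark at least $f(S)$. Then $P$ is log-concave.*

*Proof.* Fix $f_0,f_1$ and put $f_\lambda=(1-\lambda)f_0+\lambda f_1$. By monotone convergence we may assume that $f_0,f_1\le R$ and that $E$ is bounded. Only points with marks at most $R$ then matter.

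For $M>R$, condition on the positions of the points with marks at most $M$. Their marks are independent and uniform on $[0,M]$, and the constraints are linear in the marks and $\lambda$. By Prékopa's theorem, the conditional probability $P_M(\lambda)$ is log-concave in $\lambda$.

Now mark these positions twice, independently. With probability at least $1-|E|R^2/M$, no position receives two marks below $R$. The positions that receive exactly one such mark form two independent Poisson processes, with intensities multiplied by $1-R/M$. Hence $\mathbb EP_M(\lambda)^2\to P(f_\lambda)^2$ as $M\to\infty$. Since $\mathbb EP_M(\lambda)=P(f_\lambda)$, we get $P_M(\lambda)\to P(f_\lambda)$ in $L^2$, and log-concavity passes to the limit. ∎

An *arc* is a nonempty interval of $\mathbb Z_n$, possibly the whole circle. A *detour* from $\gamma$ is a loop $\gamma'$ that differs from $\gamma$ exactly on an arc $S$. Its *displacement* $\eta=x'-x$ has support $S$, and

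$$H(\gamma')-H(\gamma)=\sum_{i\in S}(w_i'-w_i)+\langle Ax,\eta\rangle+Q(\eta).\tag{2.3}$$

Let $\mathcal D$ be the set of all $\eta$ whose support is an arc. For bounded measurable $\theta:\mathcal D\to\mathbb R$, define

$$Z(\theta)=\mathbb E\,\#\{\gamma:\ H(\gamma)\le H(\gamma')+\theta(\eta)\text{ for every detour }\gamma'\}.$$

**Lemma 2.** *The function $Z$ is finite, nondecreasing and log-concave, and $Z(0)=1$.*

*Proof.* Apply the Mecke formula and translate layer $i$ by $-x_i$. By (2.3), $Z(\theta)$ is the integral over $(x,w)$ of a probability as in Lemma 1, with thresholds

$$\sum_{i\in S}w_i-\langle Ax,\eta\rangle-Q(\eta)-\theta(\eta).$$

These are affine in $(x,w,\theta)$, so Lemma 1 and Prékopa's theorem give log-concavity. Keeping only $S=\mathbb Z_n$ bounds the integrand by $\mathbb P(L\ge H(x,w)-\sup\theta)$, which is integrable. Finally, energy differences add over non-adjacent arcs, so $\Gamma$ is the only loop that no detour improves. ∎

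Put $\sigma_n=1+\mathbb E|T_n-\mathbb ET_n|$.

**Lemma 3.** *We have $\mathbb E\exp(|T_n-\mathbb ET_n|/(C\sigma_n))\le2$. For $R\ge2$,*

$$\mathbb E\sup_{|y|,|z|\le R}\Big|T_n(y,z)-\frac{|y-z|^2}{2n}-\mathbb ET_n\Big|\le C_d\,\sigma_n\log R.$$

*Proof.* By Lemma 1, $\mathbb P(T_n\ge a)$ is log-concave in $a$. So is $\mathbb P(T_n\le a)$: it is the integral in the last proof, for paths with fixed ends and $\theta=0$, restricted by the convex condition that the cost be at most $a$. Each function changes by a factor of at least three between $\mathbb ET_n-4\sigma_n$ and $\mathbb ET_n+4\sigma_n$. This gives exponential tails at scale $\sigma_n$.

Let $f(y,z)$ be the expression inside the absolute value. For any $(y_0,z_0)$, the function $f-|y-y_0|^2-|z-z_0|^2$ is concave. The supremum of $|f|$ on a unit ball is therefore at most $C_d$ times one plus its average on the doubled ball. By (2.1) and Jensen's inequality, this average satisfies the same exponential moment bound. A union bound over $C_dR^{2d}$ balls completes the proof. ∎

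### 2.2 Lagrange multipliers

For $\mathcal A\subset\mathcal D$, let $G(\mathcal A)$ be the least value of $H(\gamma')-L$ over detours from $\Gamma$ with displacement in $\mathcal A$. Then

$$\mathbb P(G(\mathcal A)\ge g)=Z(-g1_{\mathcal A})\quad\text{for }g\ge0.\tag{2.4}$$

As $G(\mathcal D)>0$ almost surely, the concave function $\log Z$ is bounded near $0$ in the supremum norm. By the Hahn–Banach theorem there is a linear functional $\nu$ such that

$$\log Z(\theta)\le\nu(\theta)\quad\text{for all bounded measurable }\theta.\tag{2.5}$$

It is positive because $Z$ is nondecreasing. By averaging, we take it invariant under rotations and reflections of $\mathbb Z_n$ and under $\eta\mapsto-\eta$. Write $\nu(\mathcal A)=\nu(1_{\mathcal A})$. From (2.4) and (2.5),

$$\mathbb EG(\mathcal A)\le1/\nu(\mathcal A).\tag{2.6}$$

Define

$$N(s)=\nu\{\eta:\ \eta_i\ne0\text{ for }1\le i\le s\}.$$

Taking $\theta=-g1_{\{\eta_0\ne0\}}$ in the proof of Lemma 2 amounts to replacing $w_0$ by $w_0+g$. Hence

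$$G(\{\eta_0\neq0\})\overset{\text{law}}{=}W_0,\tag{2.7}$$

and (2.2) gives $N(1)\le C_d$.

For $a\in\mathbb R^{\mathbb Z_n}$, write $a(x)=\sum_ia_ix_i\in\mathbb R^d$ and $\|a\|_*^2=\langle a,A^{-1}a\rangle$. The next lemma is a form of the susceptibility sum rule of droplet theory [13].

**Lemma 4.** *For every $B>0$ we have $\nu(\min\{|a(\eta)|^2,B\})\le4d\|a\|_*^2$.*

*Proof.* Fix a coordinate $j$ and set $\phi(f)=\max_\gamma\{fa(x)_j-H(\gamma)\}$. Completing the square shows that $\|a\|_*^2f^2/2-\phi(f)$ is the minimal energy after a shear proportional to $f$. So $\phi''$ is a stationary random measure of intensity $\|a\|_*^2$. By the maximal inequality, with probability at least $1-2\|a\|_*^2/\lambda$,

$$\phi(f)\le\phi(0)+f\phi'(0)+\lambda f^2/2\quad\text{for all }f.$$

On this event every detour from $\Gamma$ satisfies $H(\gamma')-L\ge a(\eta)_j^2/(2\lambda)$. By (2.5),

$$\nu(\min\{a(\eta)_j^2,B\})\le-2\lambda\log(1-2\|a\|_*^2/\lambda).$$

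Send $\lambda\to\infty$ and sum over $j$. ∎

For an arc $I$, let $\Pi^I$ be the environment obtained by replacing the layers in $I$ with independent copies. Suppose that every $\eta\in\mathcal A$ has support containing $I$. Let $\gamma^{\mathcal A}$ be the cheapest loop of $\Pi^I$ whose displacement from the original minimizer $\Gamma$ lies in $\mathcal A$. It exists almost surely for all the sets $\mathcal A$ used below.

**Lemma 5.** *We have $\mathbb E(H(\gamma^{\mathcal A})-L)_+\le1/\nu(\mathcal A)$.*

*Proof.* Condition on $\Gamma$ and on the layers outside $I$. By the Mecke formula, the remaining points in $I$ form a Poisson process conditioned on the decreasing event that $\Gamma$ is optimal. The positive part of the least energy difference (2.3) over $\mathcal A$ is a decreasing function of these points. By the Harris inequality, removing the conditioning can only lower its mean. Thus the left side is at most $\mathbb EG(\mathcal A)$, and (2.6) applies. ∎

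Set $D_rx_i=2\cosh(r/t)x_i-x_{i+r}-x_{i-r}$.

**Lemma 6.** *If $r\le t$ and $2r<n$, then $N(2r)\,\mathbb E|D_rX_0|^2\le Cdr$.*

*Proof.* Let $\phi_i=\sinh((r-|i|)_+/t)/\sinh(1/t)$ and $a=A\phi$. Then $a(x)=D_rx_0$ and

$$\alpha:=\|a\|_*^2=\sinh(2r/t)/\sinh(1/t)\le4r.$$

Put $v=\mathbb E|a(X)|^2$ and $I=[-r,r)$. Let $\mathcal A$ consist of the displacements whose support contains $I$ and for which $|a(\eta)|^2\le v/16$. Lemma 4 gives $N(2r)\le\nu(\mathcal A)+64d\alpha/v$.

Shear $\Pi^I$ by $-\phi_i\,a(X)/\alpha$. Only new layers move, and they are independent of $X$, so the sheared environment has the original law. If $\eta$ is the displacement of $\gamma^{\mathcal A}$, the image of this loop has energy

$$H(\gamma^{\mathcal A})-\frac{|a(X)|^2}{2\alpha}-\frac{a(X)\cdot a(\eta)}{\alpha}.$$

Its mean is at least $\mathbb EL$. Hence $\mathbb E(H(\gamma^{\mathcal A})-L)\ge v/(4\alpha)$, and Lemma 5 gives $\nu(\mathcal A)\le4\alpha/v$. ∎

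We extrapolate a loop to time $0$ from the future and from the past by

$$Y_\pm(x)=2\cosh(r/t)x_{\pm r}-x_{\pm2r}=x_0+D_rx_{\pm r}.$$

The locations reached by nearly optimal loops are recorded in the sets

$$\Omega_\pm(h)=\Big\{z\in\mathbb R^d:\ \min_\gamma\big(H(\gamma)+|Y_\pm(x)-z|^2/r\big)\le L+h\Big\}.$$

Let $B_\rho$ be the ball of radius $\rho$ about the origin.

**Lemma 7.** *If $r\le t$ and $10r\le n$, then*

$$\mathbb E|\Omega_\pm(h)|\le|B_{\sqrt{hr}}|\exp(Cd+4hN(2r)).$$

*Proof.* Consider $Y=Y_-$. For $z\in\Omega_-(h)$, let $\gamma$ attain the minimum and put $\zeta=Y(x)-z$. Then $|\zeta|^2\le hr$, and $\gamma$ is counted by $Z(\theta_\zeta)$, where

$$\theta_\zeta(\eta)=\min\big\{h,\ (|\zeta+Y(\eta)|^2-|\zeta|^2)/r\big\}.$$

Thus $\mathbb E|\Omega_-(h)|\le\int_{|\zeta|^2\le hr}e^{\nu(\theta_\zeta)}d\zeta$. Averaging over $\pm\eta$ gives

$$\nu(\theta_\zeta)\le\nu(\min\{h,|Y(\eta)|^2/r\}).$$

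Only arcs containing $-r$ or $-2r$ contribute to the right side. Those with at least $4r$ sites contain one of four fixed arcs of $2r$ sites, so they contribute at most $4hN(2r)$. For the others $\eta_{3r}=0$, so $Y(\eta)=a(\eta)$ with

$$a(x)=2\cosh(r/t)(x_{-r}-x_{3r})-(x_{-2r}-x_{3r}).$$

By Cauchy–Schwarz, $\|a\|_*^2\le Cr$. Lemma 4 bounds their contribution by $Cd$. ∎

### 2.3 Comparison of scales

The factor $1/d$ in the upper bound comes from the following proposition.

**Proposition 1.** *There is an absolute integer $K\ge10$ with the following property. Let $s=Kr\le t/4$, and let $\mathcal A_+$ consist of the displacements whose support contains $[0,s]$ but neither $-r$ nor $-2r$. Then*

$$\nu(\mathcal A_+)\le\frac{100}{d}N(2r)\qquad\text{and}\qquad N(2r)\ge\frac{c_d}r.$$

*Proof.* Let $\mathcal A_-$ be the mirror image of $\mathcal A_+$ in time. Put $\Pi^+=\Pi^{[0,s]}$ and $\Pi^-=\Pi^{[-s,0]}$, with independent new layers, and let $\gamma^\pm=\gamma^{\mathcal A_\pm}$. Then $\gamma^+$ has the same value of $Y_-$ as $\Gamma$, and $\gamma^-$ has the same value of $Y_+$.

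The *excess* of a loop is its energy minus the minimal energy of its environment. Each of $\gamma^\pm$ has mean excess

$$\Delta=\mathbb E(H(\gamma^+)-L)\ge0.$$

Lemma 5 gives $\Delta\le1/\nu(\mathcal A_+)$. We also have $\Delta\le C_ds$. Indeed, choose in each new layer the point minimizing $w+|x-X_i|^2$, and note that the term $\langle AX,\eta\rangle$ in (2.3) has mean zero. It therefore suffices to prove that

$$\Delta N(2r)\ge d/100.$$

Suppose not. Put $g=d/N(2r)$, or take $g$ large if $N(2r)=0$. By Lemma 6,

$$\Delta\le g/100,\qquad gN(2r)\le d,\qquad\mathbb E|Y_+(X)-Y_-(X)|^2\le Cgr.$$

Choose an absolute $C_1\ge1$ so that $|Y_+(X)-Y_-(X)|\le\rho:=C_1\sqrt{gr}$ with probability at least $0.95$.

*Step 1: two sets that nearly meet.* Let $\psi$ equal $1$ on $[-2r,2r]$, vanish outside $(-s,s)$, and be linear in between. Then $\frac12\langle\psi,A\psi\rangle\le4/s$. Let $\tau_b$ be the shear by $\psi_ib$, with $b$ uniform in $B_R$ and $R^2=gs/400$. Averaged over $b$, this shear raises the energy of any loop by at most $g/100$.

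Call a loop $\gamma$ of $\Pi^+$ *robust* if the excess of $\tau_b\gamma$ in $\tau_b\Pi^+$, averaged over $b$, is at most $g/2$. For $\gamma^+$ this average has mean at most $g/50$, so $\gamma^+$ is robust with probability at least $0.96$. Define

$$E=\{Y_-(x):\gamma\text{ is robust in }\Pi^+\},\qquad E'=\{Y_+(x):\gamma\text{ has excess at most }g\text{ in }\Pi^-\}.$$

The loops $\gamma^\pm$ show that

$$\mathbb P(\operatorname{dist}(E,E')\le\rho)\ge0.9.\tag{2.8}$$

*Step 2: the sets are small and independent.* Let $\mathcal O$ be generated by the layers outside $[-s,s]$. Given $\mathcal O$, the environments $\Pi^\pm$ are independent, and each has the conditional law of $\Pi$, which is invariant under $\tau_b$.

Put $h=g+4\rho^2/r$ and $V_\pm=\mathbb E[\,|\Omega_\pm(h)|\mid\mathcal O]$. By Lemma 7, $\mathbb EV_\pm\le e^{C_2d}|B_\rho|$, where $C_2$ is absolute and does not depend on $K$.

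If $\operatorname{dist}(z,E)\le2\rho$, then for at least half of all $b$ the point $z+(2\cosh(r/t)-1)b$ lies in the set $\Omega_-(h)$ of $\tau_b\Pi^+$. If $\operatorname{dist}(z,E')\le\rho$, then $z$ lies in the set $\Omega_+(h)$ of $\Pi^-$. Hence

$$\mathbb P(\operatorname{dist}(z,E)\le2\rho\mid\mathcal O)\le\frac{2V_-}{|B_R|},\qquad\int\mathbb P(\operatorname{dist}(z,E')\le\rho\mid\mathcal O)\,dz\le V_+.$$

On the event in (2.8), both distance conditions hold throughout a ball of radius $\rho$. Conditional independence gives

$$\mathbb P(\operatorname{dist}(E,E')\le\rho\mid\mathcal O)\le\frac{2V_-V_+}{|B_\rho||B_R|}.$$

With probability at least $0.8$, both $V_\pm$ are at most $10e^{C_2d}|B_\rho|$. Since $\rho/R=20C_1/\sqrt K$, we obtain

$$0.9\le0.2+200\big(20C_1e^{2C_2}/\sqrt K\big)^d.$$

This is false for a sufficiently large absolute $K$. ∎

**Theorem 2.** *There is an absolute $d_0$ such that for $d\ge d_0$ there is $0<\delta\le\min\{C/d,1/2\}$, depending only on $d$, with*

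$$N(s)\ge c_d\,t^{-\delta}\quad\text{for }1\le s\le c_dt.$$

*Proof.* For $j<n$, the difference $m(j)=N(j)-N(j+1)$ is the $\nu$-mass of the proper arcs with a given first site and at least $j$ sites. In particular, $m$ is nonincreasing.

Put $M=K+1$ and suppose that $M^2r\le t/(8d)$. An arc that starts in $(-r,0]$ and has at least $Mr$ sites satisfies the conditions defining $\mathcal A_+$, unless it has at least $n-2r$ sites. Since $m(n-2r)\le N(r)/(n-3r)$, Proposition 1 gives

$$r\,m(Mr)\le\nu(\mathcal A_+)+r\,m(n-2r)\le101N(r)/d.$$

Write $N_j=N(M^j)$ and $\varepsilon=101M^2/d$. For indices with $M^j\le t/(8d)$, we have shown

$$N_{j-1}-N_j\le\varepsilon N_{j-2},\qquad N_j\ge c_dM^{-j},\qquad N_0\le C_d.$$

Take $d_0$ so large that $2\varepsilon\le1/(2M)$. The last two bounds show that the ratios $N_{j+1}/N_j$ cannot all be below $2\varepsilon$ for more than $C_d$ initial steps. By the first bound, once a ratio is at least $2\varepsilon$, the next is at least $1/2$, and all later ones are at least $1-2\varepsilon$. Hence $N_j\ge c_d(1-2\varepsilon)^j$. Define $\delta$ by $M^{-\delta}=1-2\varepsilon$. ∎

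## 3 Large time asymptotics of $T_n$

We prove the upper bound of Theorem 1 in Section 3.1 and the lower bound in Section 3.2.

### 3.1 Upper bound

**Theorem 3.** *With $d\ge d_0$ and $\delta$ as in Theorem 2, $\mathbb E|T_n-\mu n|\le C_dn^\delta$.*

*Proof.* We first show that

$$\mathbb E|X_0|^2\le C_dt^{1+\delta},\qquad\mathbb E|L_{t,t}-\mathbb EL_{t,t}|\le C_dt^\delta.\tag{3.1}$$

We may assume that $t$ is large. By stationarity and the triangle inequality,

$$(2\cosh(r/t)-2)\|X_0\|_{L^2}\le\|D_rX_0\|_{L^2}.$$

The first bound follows from Lemma 6 and Theorem 2, with $r$ a small multiple of $t$.

For the second, take $n=t$ and an arc $I$ of at most $c_dt$ sites. Lemma 5, applied to all displacements covering $I$, gives $\mathbb E(L(\Pi^I)-L)_+\le C_dt^\delta$. The negative part has the same mean. Replacing all layers in $C_d$ such batches proves the bound.

*The mean.* Let $\widetilde T_n$ be defined like $T_n$, with $\frac{\kappa_n}2\sum|x_i|^2$ added to the cost, and put $b(n)=\mathbb E\widetilde T_n-\mu n\ge0$. Concatenating minimizers of a fixed length shows that $b(n)=o(n)$. Closing up a path shows that $L_{n,n}\le\widetilde T_n$.

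Using the minimizer for the parameter $2t$ as a competitor, we get from (3.1)

$$\mathbb EL_{n,t}\le\mathbb EL_{n,2t}+C_dn\,t^{\delta-1}.$$

Sum this over dyadic multiples of $t$. For $n=2^jt$ with $j$ large, it follows that $\mathbb EL_{n,t}\le n(\mu+C_dt^{\delta-1})$.

Cut from this minimizer the segment through layers $1,\dots,t$, with endpoints $y=(X_0+X_1)/2$ and $z=(X_t+X_{t+1})/2$. Its mean cost, including the term in $\kappa_t$, is at most $\mu t+C_dt^\delta$. Also $\mathbb E|y|^2+\mathbb E|z|^2\le C_dt^{1+\delta}$.

Place $k\le t/2$ new independent layers at each end. Join $0$ to $y$, and $z$ to $0$, by linearly sheared minimizers for $\widetilde T_k$. The shear moves each point by at most $|y|$ or $|z|$, and $2\kappa_{t+2k}\le\kappa_k$. So the calculation behind (2.1) gives

$$b(t+2k)\le2b(k)+C_dt^\delta(1+t/k).\tag{3.2}$$

Given a large $n$, choose $k=\lfloor4^{-1/\delta}n\rfloor$ and $t=n-2k$. Then $2k^\delta\le n^\delta/2$, and induction yields $b(n)\le C_dn^\delta$.

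*The fluctuations.* By (3.1), we now have $\mathbb E(L_{t,t}-\mu t)_+\le C_dt^\delta$. Repeat the construction, taking as the middle segment the entire minimizer for $L_{t,t}$, cut at a midpoint. This shows that $\mathbb E(T_n-\mu n)_+$ also satisfies the recursion (3.2), and so is at most $C_dn^\delta$. Since $\mathbb ET_n\ge\mu n$, the same holds for the negative part. ∎

### 3.2 Lower bound

In this section $d\ge1$ and $t=n$. Write $w(S)=\sum_{i\in S}w_i$. By the Mecke formula and (2.3), given $\Theta=(X,\Pi\setminus\Gamma)$, the vector $W$ is uniform on a polytope

$$\mathcal P=\{w\ge0:\ w(S)\le c_S\text{ for all arcs }S\},$$

where the $c_S$ depend on $\Theta$. We call $c_S-W(S)$ the *slack* of $S$. In place of $\nu$ we use the densities of the slacks at zero:

$$f_S=\mathbb E\lim_{\varepsilon\downarrow0}\varepsilon^{-1}\mathbb P(c_S-W(S)<\varepsilon\mid\Theta),\qquad F(s)=\sum_{S\supset[1,s]}f_S.$$

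Let $G_s$ be the least slack among arcs containing $[1,s]$. Distinct arcs give non-parallel hyperplanes, so Fatou's lemma gives $\liminf\varepsilon^{-1}\mathbb P(G_s<\varepsilon)\ge F(s)$. By (2.4) and Lemma 2,

$$\mathbb P(G_s\ge g)\le e^{-gF(s)}.\tag{3.3}$$

In particular $F(1)\le C_d$, by (2.7).

For $B=(0,\ell]$ and $B'=(2\ell,3\ell]$, consider the density of $W(B)$ given $\Theta$, the marks outside $B\cup B'$, and the total mark. Let $q(\ell)$ be the mean of its maximum. Thus $1/q(\ell)$ measures how much cost the two blocks can exchange. We have

$$q(\ell)\le2F(1).\tag{3.4}$$

To see this, differentiate the uniform density on $\mathcal P$ in the direction $e_i$. The result is a signed measure of total mass zero, whose negative part lies on the facets with $S\ni i$. Its total variation therefore has mean $2F(1)$. Now use the direction $e_i-e_j$ with $i\in B$ and $j\in B'$. Taking marginals does not increase total variation, and a density on $\mathbb R$ has variation at least twice its maximum.

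We need a monotone coupling of a kind familiar for random surfaces [23].

**Lemma 8.** *Let $\mathcal K\subset\mathbb R^m$ be defined by bounds on differences $z_j-z_i$. Fix some of the coordinates in two ways, $\phi$ and $\phi'$, with $\alpha\le\phi'-\phi\le\beta$. If both sections have finite positive volume, their uniform laws can be coupled so that $\alpha\le z'-z\le\beta$ in every coordinate.*

*Proof.* Holley's inequality [15] states that a probability density $g$ stochastically dominates a probability density $f$ if $f(x)g(y)\le f(x\wedge y)g(x\vee y)$. The set $\mathcal K$ is closed under $\wedge$, $\vee$ and the addition of constants. So $z'$ lies stochastically between $z+\alpha$ and $z+\beta$. Sample one free coordinate by the quantile coupling, regard it as fixed, and repeat. ∎

When the total mark is fixed, the lemma applies to the partial sums of the marks.

**Lemma 9.** *There are absolute constants $C_0\ge1$ and $\Lambda$, a power of $4$, such that*

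$$q(\Lambda\ell)\le\tfrac14q(\ell)+C_0\big(F(\ell/\Lambda)-F(\ell)\big)$$

*whenever $\Lambda$ divides $\ell$ and $3\Lambda\ell\le n$.*

*Proof.* Write $\Lambda=4k$. Consider the $2k$ blocks $(2i\ell,(2i+1)\ell]$ inside $I=(0,\Lambda\ell]$, together with their translates by $2\Lambda\ell$. Condition on $\Theta$, the marks outside these blocks, and the total mark. Denote conditional expectation and probability by $\mathbf E$ and $\mathbf P$.

Call an arc *long* if it has at least $\ell$ sites. Let $b$ be the sum of the conditional densities of the slacks at zero, over long arcs that meet some block but do not contain all of them. Such an arc has an end in $(0,3\Lambda\ell]$. The sum of $f_S$ over proper arcs with a given first site and at least $j$ sites is $F(j)-F(j+1)$, which is nonincreasing in $j$. By Fatou's lemma,

$$\mathbb Eb\le6\Lambda\ell\,(F(\ell)-F(\ell+1))\le12\Lambda\,(F(\ell/\Lambda)-F(\ell)).\tag{3.5}$$

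*Step 1: integration by parts.* A short arc meets at most one block. So the vector $y$ of block sums, which lies in a hyperplane, has log-concave density $a(y)p(y)$ with $p(y)\propto\prod_ip_i(y_i)$. Here $p_i(y_i)$ is the volume of the set of marks in block $i$ that sum to $y_i$ and satisfy the short constraints. The factor $a(y)$ is the probability that independent uniform samples from these sets satisfy the long constraints. We set $a=0$ where $p=0$.

Each $p_i$ is log-concave, compactly supported and piecewise polynomial. It is continuous because no short arc contains a block. Hence it is Lipschitz.

Let $e=e_i-e_j$. We claim that, for bounded $\psi$ such that $\psi p$ is Lipschitz in the direction $e$,

$$\big|\mathbf E[\partial_e(\psi p)/p]\big|\le8b\|\psi\|_\infty.\tag{3.6}$$

By Lemma 8, we can pass from $y$ to $y+\varepsilon e$ while changing every arc sum by at most $4\varepsilon$. So where $p(y+\varepsilon e)>0$, the difference $a(y)-a(y+\varepsilon e)$ is at most the probability $r_\varepsilon(y)$ that the long constraints hold and one of those counted in $b$ has slack below $4\varepsilon$. For $\psi\ge0$, it follows that

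$$\int\big[(\psi p)(y+\varepsilon e)-(\psi p)(y)\big]a(y)\,dy\le\|\psi\|_\infty\int p(y+\varepsilon e)r_\varepsilon(y)\,dy\le\|\psi\|_\infty(4\varepsilon b+o(\varepsilon)).$$

The last step uses that $p$ is Lipschitz and $\int r_\varepsilon\to0$. Divide by $\varepsilon$ and apply the result to $\pm e$ and $\psi_\pm$. This proves (3.6).

*Step 2: distant blocks.* Put $\lambda_i=p_i'(y_i)/p_i(y_i)$. For neighboring blocks $i,j$, let $\hat q_{ij}$ be the $\mathbf E$-mean of the maximal density of $y_i$ given all block sums other than $y_i,y_j$. Further conditioning increases the mean of a maximal density, so $\mathbb E\hat q_{ij}\le q(\ell)$. Unimodality gives $|\mathbf E\partial_e\psi|\le2\hat q_{ij}\|\psi\|_\infty$ for smooth $\psi$. By (3.6),

$$\mathbf E|\lambda_i-\lambda_j|\le2\hat q_{ij}+8b.$$

Group the blocks in $I$ into $k$ neighboring pairs $(i,j)$, with translates $(i',j')$. Apply (3.6) with $e=e_j-e_{j'}$ and $\psi=\operatorname{sgn}(\lambda_i-\lambda_{i'})$, which is constant along $e$. We get

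$$\mathbf E|\lambda_i-\lambda_{i'}|\le8b+\mathbf E|\lambda_i-\lambda_j|+\mathbf E|\lambda_{i'}-\lambda_{j'}|.$$

The average $\xi$ of these $k$ quantities therefore satisfies $\mathbb E\xi\le4q(\ell)+24\,\mathbb Eb$.

*Step 3: averaging.* Put $\beta=10(\xi+8kb)$. For each of the $k$ indices $i$, hold $y_i+y_{i'}$ fixed and regard $\pi=p_ip_{i'}$ as a function of $y_i$. Define $\psi_i\in[0,1]$ and $s_i$ by

$$\psi_i\pi=\min\Big\{\pi,\ \beta\int_{-\infty}^{y_i}\pi,\ \beta\int_{y_i}^\infty\pi\Big\},\qquad s_i=(\psi_i\pi)'/\pi.$$

Log-concavity of $\pi$ gives $|\pi'|/\pi\le\beta$ where $\psi_i=1$. Hence $|s_i|\le\beta$ almost everywhere.

Apply (3.6) in the direction $e_i-e_{i'}$ to $\min\{1,\beta\pi^{-1}\int_{-\infty}^{y_i}\pi\}$ and to its mirror image. This gives

$$\beta\,\mathbf P(\psi_i<1)\le2\big(\mathbf E|\lambda_i-\lambda_{i'}|+8b\big),$$

so the average of $\mathbf P(\psi_i<1)$ is at most $1/5$. Applying (3.6) to $\psi_is_l$ with $l\ne i$ gives $|\mathbf Es_is_l|\le8b\beta$. Thus $\mathbf E(\sum_is_i)^2\le2k\beta^2$.

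Let $m$ be the maximum of the conditional density of $W(I)$. This density is log-concave, so some interval of length $C/m$ has mass at least $0.9$. Let $\phi$ rise linearly from $0$ to $1$ across that interval and be constant on either side. Applying (3.6) to $\psi_i\phi(W(I))$ and summing over $i$, we obtain

$$0.7\,km/C\le\sqrt{2k}\,\beta+8kb.$$

Therefore

$$q(\Lambda\ell)\le\mathbb Em\le Ck^{-1/2}q(\ell)+C\sqrt k\,\mathbb Eb.$$

Take $k$ to be a large power of $4$ and use (3.5). ∎

Write $F_j=F(\Lambda^j)$ and $q_j=q(\Lambda^j)$.

**Lemma 10.** *If $4\Lambda^J+1<n$, then $\sum_{j=1}^JF_j/q_j\le C(J+d\log n)+C_d$.*

*Proof.* For $2\le i<n$, let $\mathcal P_i^-$ and $\mathcal P_i^+$ be the projections of $\mathcal P$ on the first $i$ and the last $n-i$ coordinates. Let $v_i(w)$ be the volume of the set of continuations of $(w_1,\dots,w_i)$ to a point of $\mathcal P$. Set

$$h_i(w)=\log\big(v_i(w)/|\mathcal P_i^+|\big)\le0.$$

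We claim that

$$\mathbb Eh_i(W)\ge-2d\log n-C_d.\tag{3.7}$$

Let $\rho(x,w)=(2\pi n^2)^{-d/2}e^{-|x|^2/(2n^2)-w}$. By the Mecke formula,

$$\mathbb E\big[e^{-h_i(W)}\rho(\Gamma_1)\rho(\Gamma_i)\big]\le\mathbb E\sum_\gamma\rho(\gamma_1)\rho(\gamma_i)\,1\{w\in\mathcal P_i^-\times\mathcal P_i^+\},$$

where the polytope on the right is formed from $(x,\Pi\setminus\gamma)$. A loop counted in this sum is optimal on each of the two arcs between $\gamma_1$ and $\gamma_i$, so these two points determine it. The right side is therefore at most $(\int\rho)^2=1$. Jensen's inequality and (2.2) give (3.7).

Let $I\subset[2,n)$ be an interval with consecutive quarters $B_0,B_1,B_2,B_3$ of length $\ell$. Put $g=1/(4q(\ell))$. Given $\Theta$, the marks outside $B_1\cup B_3$, and the total mark, sample two independent values of the sum over $B_1$. Complete them to vectors $W,W'$ by Lemma 8. Each vector has the original law.

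With probability at least $1/4$, we have $D:=W(B_1)-W'(B_1)\ge g$. On this event, every partial sum of $W-W'$ lies in $[0,D]$. Replacing $W$ by $W'$ on $B_1$ then raises no arc sum, except possibly for arcs inside $B_1$, whose constraints $W'$ already satisfies. It lowers the sum of every arc containing $B_1$ by at least $g$.

So, for $i\in B_2$, every continuation of $W_{\le i}$ is a continuation of $W'_{\le i}$ for which all arcs containing $B_1$ have slack at least $g$. Hence $v_i(W)/v_i(W')$ is at most the conditional probability of this slack event given $(\Theta,W'_{\le i})$. By (3.3) and Doob's inequality, this probability is at most $16e^{-gF(\ell)}$ for all $i$, except on an event of probability at most $1/16$.

Write $h(B)=\max_{i\in B}h_i(W)$, and define $h'(B)$ likewise with $W'$. Since $h(B_0)=h'(B_0)$, with probability at least $3/16$ we have

$$gF(\ell)-\log16\le h'(B_2)-h(B_2)\le[h'(I)-h'(B_0)]+[h(I)-h(B_2)].$$

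Both brackets are nonnegative, so

$$F(\ell)/q(\ell)\le C+C\sum_{k=0}^3\mathbb E[h(I)-h(B_k)].$$

Average this over the $4$-adic subintervals of $(1,4\Lambda^J+1]$ of length $4\ell$, and sum over the scales. The differences telescope, and (3.7) bounds their sum. ∎

**Theorem 4.** *For every $d\ge1$ and all large $s$, we have $\sigma_s\ge s^{c/d}$.*

*Proof.* Take $n=t=s^3$, and let $J$ be the largest integer with $\Lambda^{2J}\le s$. We first show that

$$F_J\le C_de^{-cJ/d}.\tag{3.8}$$

We may assume that $F_J>0$. By Lemma 10, at least half of the indices $j\le J$ have $F_j/q_j\le Cd$. Hence

$$\sum_{j=1}^J\min\{q_j/F_j,1\}\ge cJ/d.\tag{3.9}$$

Put $a_j=q_j/F_{j-1}$ and $R_j=F_{j-1}/F_j\ge1$. Lemma 9 gives $a_{j+1}\le R_ja_j/4+C_0(R_j-1)$, so $1+a_{j+1}\le(1+a_j/4)R_j^{C_0}$. It follows that

$$\log(1+a_{j+1})\le\log(1+a_j)-\tfrac13\min\{a_j,1\}+C_0\log R_j.$$

By (3.4), $a_1\le2$. Also $\min\{q_j/F_j,1\}\le\min\{a_j,1\}+\log R_j$. Summing, we see that the left side of (3.9) is at most $C+C\log(F_0/F_J)$. This proves (3.8).

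Iterating Lemma 9 from $J+1$ to $2J$, and using (3.4) and (3.8), we get

$$q(\ell)\le C_ds^{-c/d}\quad\text{for }\ell=\Lambda^{2J}.\tag{3.10}$$

It remains to pass from loops to paths. Cut from $\Gamma$ the segment through the layers $(\ell-s,\ell]$, with endpoints $y,z$ at the adjacent midpoints. Let $\Xi$ be its cost, without the term in $\kappa_n$. With probability at least $0.9$, we have $\Xi\le C_ds$ and $|y|,|z|\le C_dn$.

On this event, both the segment and the minimizer for $T_s(y,z)$ in the same layers stay within $C_ds$ of $y$. Their terms in $\kappa_n$ thus differ by at most $C_ds^2/n\le1$. Optimality of $\Gamma$ gives $0\le\Xi-T_s(y,z)\le1$. By Lemma 3, with probability at least $1/2$,

$$\Big|\Xi-\frac{|y-z|^2}{2s}-\mathbb ET_s\Big|\le C_d\,\sigma_s\log s.$$

Under the conditioning that defines $q(\ell)$, the expression inside the absolute value is $W((0,\ell])$ plus a constant. Hence $1/2\le C_d\,q(\ell)\,\sigma_s\log s$. The theorem follows from (3.10) after decreasing $c$. ∎

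*Proof of Theorem 1.* The lower bound follows from Theorem 4, since $(\operatorname{Var}T_n)^{1/2}\ge\sigma_n-1$. For $d\ge d_0$, the upper bound follows from Theorem 3 and the exponential moment bound in Lemma 3. For $d<d_0$, use the trivial estimate $\|T_n\|_{L^2}\le C_dn$ and increase $C$. ∎

As an application, we bound the error in the continuum limit. Put $u_n(x)=n^{-1}T_n(0,nx)$ and $U(x)=\mu+|x|^2/2$. Thus $U$ is the fundamental solution at time one of $u_t+\frac12|Du|^2=\mu$.

**Theorem 5.** *There are absolute constants $c,C>0$ such that, for every $d\ge1$, every $R>0$ and all large $n$,*

$$n^{-1+c/d}\le\mathbb E\|u_n-U\|_{L^\infty(B_R)}\le n^{-1+C/d}.$$

*Moreover, the minimizing path for $T_n$ satisfies $\mathbb E\max_i|x_i|\le n^{1/2+C/d}$.*

*Proof.* The upper bound on the error follows from Theorem 1 and Lemma 3. The lower bound follows by evaluating at $x=0$ and using Theorem 4.

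For the last claim, subtract $f(x_i)_j$ from the cost, where $j$ is a coordinate and $f\in\mathbb R$. Completing the square shows that the new minimum is at least $T'-nf^2/2$, where $T'$ has the law of $T_n$. So the original minimizer satisfies

$$f(x_i)_j\le T_n-T'+nf^2/2.$$

Take $f=\pm\sqrt{\sigma_n/n}$. Lemma 3 and a union bound over $i$ and $j$ give $\mathbb E\max_i|x_i|\le C_d\sqrt{n\sigma_n}\log n$, and Theorem 1 completes the proof. ∎

## References

1. S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
2. J. Baik, P. Deift and K. Johansson. On the distribution of the length of the longest increasing subsequence of random permutations. *J. Amer. Math. Soc.* 12 (1999).
3. Y. Bakhtin. Inviscid Burgers equation with random kick forcing in noncompact setting. *Electron. J. Probab.* 21 (2016).
4. Y. Bakhtin, E. Cator and K. Khanin. Space-time stationary solutions for the Burgers equation. *J. Amer. Math. Soc.* 27 (2014).
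5. Y. Bakhtin and K. Khanin. On global solutions of the random Hamilton–Jacobi equations and the KPZ problem. *Nonlinearity* 31 (2018).
6. R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier. arXiv:2604.01214.
7. I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. *Ann. Probab.* 31 (2003).
8. B. Bollobás and G. Brightwell. The height of a random partial order: concentration of measure. *Ann. Appl. Probab.* 2 (1992).
9. É. Brunet and B. Derrida. Shift in the velocity of a front due to a cutoff. *Phys. Rev. E* 56 (1997).
10. J. Calder, S. Esedoḡlu and A. O. Hero. A Hamilton–Jacobi equation for the continuum limit of nondominated sorting. *SIAM J. Math. Anal.* 46 (2014).
11. B. Cook and J. Calder. Rates of convergence for the continuum limit of nondominated sorting. *SIAM J. Math. Anal.* 54 (2022).
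12. B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.
13. D. S. Fisher and D. A. Huse. Directed paths in a random potential. *Phys. Rev. B* 43 (1991).
14. M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. *Phys. Rev. Lett.* 56 (1986).
15. S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. *J. Multivariate Anal.* 10 (1980).
16. J. M. Kim and J. M. Kosterlitz. Growth in a restricted solid-on-solid model. *Phys. Rev. Lett.* 62 (1989).
17. L. C. Lapas, M. S. Gomes-Filho and F. A. Oliveira. Chasing the KPZ exponents. arXiv:2611.26166.
18. M. Lässig and H. Kinzelbach. Upper critical dimension of the Kardar–Parisi–Zhang equation. *Phys. Rev. Lett.* 78 (1997).
19. G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2018.
20. C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. *Ann. Probab.* 23 (1995).
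21. T. J. Oliveira. Kardar–Parisi–Zhang universality class in $(d+1)$-dimensions. *Phys. Rev. E* 106 (2022).
22. A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34 (1973).
23. S. Sheffield. *Random surfaces.* Astérisque 304 (2005).
24. D. E. Wolf and J. Kertész. Surface width exponents for three- and four-dimensional Eden growth. *Europhys. Lett.* 4 (1987).
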